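# On asymptotic dimension of groups acting on CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countable group $G$ act on a CAT(0) polyhedral complex with finitely many shapes of cells. We show that
$$\operatorname{asdim}G\le\sup_\sigma\,(\operatorname{asdim}G_\sigma+\dim\sigma),$$
where $G_\sigma$ is the stabilizer of the cell $\sigma$. The action need not be proper or cocompact, and the complex need not be locally finite. The case of a Bass–Serre tree is Dranishnikov's inequality for amalgamated products. We give applications to complexes of groups and to Artin groups.

## §0 Introduction

Gromov's asymptotic dimension [Gr] is defined for any countable group by means of a proper left-invariant metric [DSm]. When a group is assembled from smaller groups, one would like to bound its dimension in terms of theirs. For amalgams of finitely generated groups Dranishnikov [Dr1] obtained the estimate
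$$\operatorname{asdim}A*_CB\le\max\{\operatorname{asdim}A,\operatorname{asdim}B,\operatorname{asdim}C+1\}.$$
Antolín and Dreesen applied it to graph products [AD], and Tselekidis extended it to HNN extensions and finite graphs of groups [Ts1].

These are results about actions on trees. For an action on a contractible complex of any dimension, cohomological dimension satisfies Quillen's inequality $\operatorname{cd}G\le\sup(\operatorname{cd}G_\sigma+\dim\sigma)$ [Se]. Its asymptotic analogue is false in this generality, since Sapir constructed closed aspherical manifolds whose fundamental groups have infinite asymptotic dimension [Sa]. The available substitute, due to Bell and Dranishnikov, is
$$\operatorname{asdim}G\le\operatorname{asdim}X+\max\operatorname{asdim}G_\sigma$$
for a finite complex of finitely generated groups with development $X$ [Be], [BD1]. This estimate is not sharp even for trees, and it requires a bound on $\operatorname{asdim}X$. Such bounds are known for CAT(0) cube complexes [W], buildings [DySc] and some systolic complexes [BCGO]. The last paper lists finiteness of the asymptotic dimension as open even for CAT(0) groups.

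By a *CAT(0) complex* we mean a piecewise Euclidean or piecewise hyperbolic polyhedral complex which is CAT(0) and has finitely many isometry types of cells. Groups act by mapping cells isometrically onto cells. Our main result (Theorem 3.1) is that every action of a countable group on a CAT(0) complex satisfies
$$(*)\qquad \operatorname{asdim}G\le\sup_\sigma\,(\operatorname{asdim}G_\sigma+\dim\sigma).$$
Equality holds, for instance, for $\mathbf Z^a\times\mathbf Z^d$ acting on $\mathbf R^d$.

The argument in [Dr1] cuts the group along edge cosets. We proceed differently. In §2 we show that a CAT(0) complex has finite asymptotic dimension and carries a Lipschitz function whose level sets are sparse on every long geodesic. In §3 we lower the dimension of $G$ one step at a time. Each step is an extension problem for maps to a sphere. The sparse level sets give a family of solutions whose Lipschitz constants are bounded on average, and the Averaging Theorem of §1 turns it into a single good solution.

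Several ideas come from elsewhere. Obstruction theory with bounded cochains was introduced into this subject in [Dr2]. For cocompact spaces, property A with a polynomial estimate like that of Lemma 2.1 appears in [LI]. Lemma 2.3 is modeled on the Adams–Ballmann theorem [AB]. Lemma 2.4 uses the color reduction of [CV], [GPS]. The combination of doubling and general position in Theorem 2.1 is inspired by the long thin covers of [BLR], [KR].

## §1 Asymptotic dimension

An *$r$-chain* is a finite sequence of points with consecutive distances $\le r$, and *$r$-components* are defined accordingly. An *$(r,D)$-coloring* of a metric space $Y$ is a coloring in which the $r$-components of each color class have diameter $\le D$. We call these components *tiles*.

The inequality $\operatorname{asdim}Y\le n$ is equivalent to each of the following conditions, required for all $r$ (see [BD2]):

- $Y$ has an $(r,D)$-coloring with $n+1$ colors for some $D$;
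- $Y$ has a uniformly bounded cover such that every $r$-ball meets at most $n+1$ members;
- $Y$ has a uniformly bounded cover of order $\le n+1$ such that every $r$-ball lies in a member.

We write $B_r(y)$ for the closed ball and $\|\cdot\|$ for the $\ell^1$-norm. An *$(\epsilon,D)$-kernel* on $Y$ is a family of finitely supported probability measures $\mu_y$, $y\in Y$, with
$$\operatorname{supp}\mu_y\subset B_D(y),\qquad\|\mu_y-\mu_{y'}\|\le\epsilon\, d(y,y').$$
It *has $k$ colors* if the set of all atoms can be $k$-colored so that each $\mu_y$ has at most one atom of each color.

**Proposition 1.1.** *An $(r,D)$-coloring with $k$ colors defines a $(6\sqrt{2k}/r,\,D+r/3)$-kernel with $k$ colors. Its atoms correspond to the tiles, and an atom has positive weight exactly on the open $r/3$-neighborhood of its tile. The map $y\mapsto\sqrt{\mu_y}\in\ell^2$ is $3\sqrt{2k}/r$-Lipschitz.*

*Proof.* Choose a point in each tile $T$. Give it the weight $\psi_T^2/\sum_{T'}\psi_{T'}^2$, where $\psi_T(y)=(1-3d(y,T)/r)_+$. The vector $(\psi_T(y))_T$ has at most one nonzero entry of each color and has $\ell^2$-norm $\ge1$. Radial projection is 1-Lipschitz outside the unit ball of $\ell^2$. Finally, $\|\mu-\nu\|\le2\|\sqrt\mu-\sqrt\nu\|_2$ for probability measures. ∎

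In this section simplicial complexes carry the $\ell^1$-metric in barycentric coordinates.

**Proposition 1.2.** *If a map $F$ is $L$-Lipschitz on every simplex of a complex, then $d(F\xi,F\xi')\le2L\|\xi-\xi'\|$ whenever $\|\xi-\xi'\|<2$.*

*Proof.* The normalization of $\min(\xi,\xi')$ lies in the carriers of both points and is within $\|\xi-\xi'\|$ of each. ∎

Let $\Delta\subset\mathbf R^m$ be the regular simplex with center $0$, inradius $1$ and vertices $e_0,\dots,e_m$. We identify $\partial\Delta$ with $S^{m-1}$ by radial projection, which is bi-Lipschitz.

**Averaging Theorem.** *Let $m\ge2$, let $P$ be a simplicial complex of dimension $\le m$, and let $P_0$ be a subcomplex. Let $\psi:P\to\Delta$ be a simplicial map with $\psi(P_0)\subset\partial\Delta$. Suppose that a homotopy $F_t:P\to\partial\Delta$, $0\le t\le\Lambda$, agrees with $\psi$ on $P_0$, is Lipschitz on each $\tau\times[0,\Lambda]$, and satisfies*
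$$\frac1\Lambda\int_0^\Lambda\operatorname{Lip}(F_t|_\tau)^{m-1}dt\le B$$
*for every simplex $\tau$. Then $\psi|_{P_0}$ extends to a map $P\to\partial\Delta$ whose Lipschitz constant is bounded in terms of $B$ and $m$ only.*

*Proof.* Integrate the pullbacks of the normalized volume form of $S^{m-1}$ over the $(m-1)$-simplices. The maps $\psi$ and $F_t$ give real cochains $\theta$ and $c_t$. We have $|\theta|\le1$, and the mean $\bar c$ of the $c_t$ is bounded in terms of $B$ and $m$. Moreover $\delta c_t=0$, and $\delta\theta(\tau)$ is the degree of $\psi|_{\partial\tau}$.

The sphere is $(m-2)$-connected. So on the $(m-2)$-skeleton there is a homotopy from $\psi$ to $F_0$ which is stationary on $P_0$ and Lipschitz on each prism. Together with $\psi$ and $F_0$ it defines, for each $(m-1)$-simplex $\sigma$, a map of $\partial(\sigma\times[0,1])$ to the sphere. Its degree is an integer. Hence $\theta-c_0=e+\delta b'$ with $e$ integral. By Stokes' formula $c_0-c_t=\delta b_t$, where $b_t$ is given by integration over the prisms of the homotopy $F$. Averaging over $t$ gives
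$$\theta-\bar c=e+\delta b,$$
where $e$ and $b$ vanish on $P_0$. Put
$$e'=e+\delta\lfloor b\rfloor=\theta-\bar c-\delta(b-\lfloor b\rfloor).$$
This cochain is integral, vanishes on $P_0$, is bounded in terms of $B$ and $m$, and satisfies $\delta e'=\delta\theta$.

Change $\psi$ inside each $(m-1)$-simplex $\sigma$ with $e'(\sigma)\ne0$ so that its integral becomes $\theta(\sigma)-e'(\sigma)$. The new map has degree zero on the boundary of every $m$-simplex, so it extends over the $m$-simplices outside $P_0$. After ordering the vertices of $P$, the problem on a simplex is determined by the values of $\psi$ and $e'$ on its faces. Thus all the maps can be taken from a finite list of Lipschitz maps depending only on $B$ and $m$. Since $\partial\Delta$ is bounded, Proposition 1.2 completes the proof. ∎

## §2 Geometry of CAT(0) complexes

Let $X$ be a CAT(0) complex of positive dimension, and put $k=\dim X+1$. It is complete, and after two barycentric subdivisions it is simplicial [BH, I.7]. We rescale the metric so that the stars of vertices have diameter $\le1$. In this section $C$ denotes constants depending only on $X$.

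The barycentric coordinates define a Lipschitz map $\xi=(\xi_v):X\to\ell^1$. Color a point by an index $j\le k$ for which its $j$-th largest coordinate exceeds the next by at least $1/k^2$. For small $\lambda\in(0,1]$, the set of vertices with the $j$ largest coordinates is constant along $\lambda$-chains of color $j$. We obtain a $(\lambda,1)$-coloring with $k$ colors, in which every tile lies in a set $\{\xi_v\ge1/k^2\}$. We call it the *basic coloring* and denote its kernel by $\phi$.

We need three facts about complete CAT(0) spaces.

First, the nearest point projection $\Pi(w,\rho)$ onto $B_\rho(w)$ is 1-Lipschitz [BH, II.2.4].

Second, the barycenter satisfies $d(\operatorname{bar}\mu,\operatorname{bar}\nu)\le\mathbf E\,d(x,y)$ for every coupling $(x,y)$ of $\mu$ and $\nu$ [St, Theorem 6.3]. In particular, this distance is at most $\|\mu-\nu\|$ times the diameter of the union of the supports.

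Third, if $v\in[w,u]$ and $v'\in[w,u']$, then
$$d(v,v')^2-\big(d(v,w)-d(v',w)\big)^2\le d(u,u')^2-\big(d(u,w)-d(u',w)\big)^2.\tag1$$
This follows from the law of cosines in the comparison triangle.

**Lemma 2.1.** *For every integer $D\ge3$ there is a $(C/\sqrt D,D)$-kernel on $X$.*

*Proof.* Fix $o\in X$ and an integer $T>D$. For $x\in X$ define a Markov chain $v_T=o,v_{T-1},\dots,v_D$. Given $v_t$, let $x'\in[v_t,x]$ satisfy $d(v_t,x')=3d(v_t,x)/t$, and draw $v_{t-1}$ from $\phi_{x'}$. If $d(v_t,x)\le t$, then $d(v_{t-1},x)\le t-1$. So the law $\mu^T_x$ of $v_D$ is supported in $B_D(x)$ when $d(o,x)\le T$.

The *affinity* of two probability measures is $\sum_v\sqrt{\mu(v)\nu(v)}=1-\frac12\|\sqrt\mu-\sqrt\nu\|_2^2$. Compare the chains for $x$ and $y$. From a common state we have $d(x',y')\le3d(x,y)/t$, so the transition measures have affinity at least $1-Cd(x,y)^2/t^2$. By the Cauchy–Schwarz inequality, this step decreases the affinity of the two laws by at most $Cd(x,y)^2/t^2$. Summing over $t>D$ gives $\|\mu_x^T-\mu_y^T\|\le Cd(x,y)/\sqrt D$. The required kernel is
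$$\mu_x=\sum_{i\ge0}\big(1-|d(o,x)/D-i|\big)_+\,\mu_x^{(i+2)D}.\qquad∎$$

Let $S\ge1$ and $0<\eta<1$. Put $a_k=S+4^k$. For $j=k,\dots,1$ in turn, choose an $(\eta/(6ka_j),D_j/2)$-kernel $\mu^j$ with $D_j\ge2a_j$, and put $a_{j-1}=4D_j^2$. Let $\mu_x=\mu_x^1\times\dots\times\mu_x^k$. We call $z\in X^k$ *admissible at $x$* if $d(x,z_j)\le D_j$ for all $j$. All atoms of $\mu_y$ are admissible at $x$ when $y\in B_S(x)$.

For $z\in X^k$ put $Q_0=\mathrm{id}$ and define successively
$$w_j=Q_{j-1}z_j,\qquad f_j(y)=d(Q_{j-1}y,w_j),\qquad Q_j=\Pi(w_j,\rho_j)\,Q_{j-1},$$
where $\rho_j=(f_j(z_{j+1})-a_j)_+$ for $j<k$, and $\rho_k=0$. Each $f_j$ is 1-Lipschitz. Let $f^z=(f_1,\dots,f_k):X\to\mathbf R^k$. Next put $b_j(y)=(f_j(y)-2a_j)_+$ and
$$u_k(y)=w_k,\qquad u_{j-1}(y)=\Pi(w_j,b_j(y))\,u_j(y),\qquad\Phi_z(y)=u_0(y).$$
The next lemma shows that $\Phi_z$ factors locally through Euclidean space.

**Lemma 2.2.** *Let $z,z'$ be admissible at $x$, and let $y,y'\in B_S(x)$. Then*

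(a) $d(\Phi_zy,\Phi_zy')\le|f^zy-f^zy'|\le d(y,y')$;

(b) $d(y,\Phi_zy)\le3a_1$, *and* $d(\Phi_zy,\Phi_{z'}y)\le6a_i$ *if $z_j=z_j'$ for all $j<i$.*

*Proof.* Let $l$ be the first index with $\rho_l=0$, and put $x_j=Q_{j-1}x$. For $j<l$ and $p\in B_{D_{j+1}}(x)$ we have $d(p,z_{j+1})\le a_j/2$. Hence
$$a_j/2\le f_j(p)-\rho_j\le3a_j/2.\tag2$$
Applying (1) with $u=v=x_j$ gives $d(x_j,Q_jp)^2\le(f_j(x)-\rho_j)^2+D_{j+1}^2$. Define convex sets $L_0=X$ and
$$L_j=L_{j-1}\cap B_{\rho_j}(w_j)\cap B_{f_j(x)-\rho_j+1}(x_j),\qquad 0<j<l.$$
By induction $Q_j(B_{D_{j+1}}(x))\subset L_j$. In particular $w_{j+1},x_{j+1}\in L_j$. The distance from $w_j$ to any point of $L_j$ is between $\rho_j-1$ and $\rho_j$.

We claim that $f_l\le2a_l$ on $B_S(x)$. For $l<k$ this follows from $f_l(z_{l+1})\le a_l$. For $l=k$ it suffices to show that $f_k(x)<4^k$. Suppose not. For $t\in\prod_{j=1}^k[0,4^j]$ put $v_k=w_k$, and let $v_{j-1}$ be the point of $[v_j,x_j]$ at distance $t_j$ from $v_j$. Inductively $v_{j-1}\in L_{j-1}$, and the segments are long enough by (2). The triangle inequality gives
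$$\rho_j+t_j-1\le d(v_{j-1},w_j)\le\rho_j+t_j,\qquad d(v_0,v_{j-1})\le(4^j-4)/3.$$
So the continuous map $t\mapsto v_0$ sends opposite faces of the $k$-cube to sets at distance $\ge3$. The open $\lambda/3$-neighborhoods of the basic tiles have diameter $<2$ and form a cover of order $\le k$. Their preimages contradict the Lebesgue covering theorem. This proves the claim.

Since $Q_l$ is constant, $w_j=w_l$ and $f_j=0$ for $j>l$. Thus $b_j(y)=0$ for $j\ge l$, and $u_{l-1}(y)=w_l\in L_{l-1}$. By convexity $u_j(y)\in L_j$ for all $j<l$. For $0<j<l$, inequality (2) gives $b_j(y)\le(\rho_j-1)_+$, so $d(u_{j-1}(y),w_j)=b_j(y)$. Now (1) gives
$$d(u_{j-1}y,u_{j-1}y')^2\le d(u_jy,u_jy')^2+(f_jy-f_jy')^2\qquad(j<l),$$
$$d(Q_jy,Q_jy')^2+(f_jy-f_jy')^2\le d(Q_{j-1}y,Q_{j-1}y')^2\qquad(j\le l).$$
Summation over $j$ proves (a).

Since $b_j(y)\le\rho_j$, the point $y_j=\Pi(w_j,b_j(y))Q_{j-1}y$ also equals $\Pi(w_j,b_j(y))Q_jy$. Therefore
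$$d(y_j,Q_{j-1}y)\le2a_j,\qquad d(u_{j-1}y,y_j)\le d(u_jy,Q_jy).$$
Descending induction gives $d(u_{j-1}y,Q_{j-1}y)\le3a_j$. This proves the first part of (b), and the second part for $i=1$. For $i>1$, the point $y_{i-1}$ and all $w_j,b_j$ with $j<i$ depend only on $z_1,\dots,z_{i-1}$. For both $z$ and $z'$, the point $u_{i-2}y$ is within $3a_i$ of $y_{i-1}$. The remaining projections are the same for $z$ and $z'$, and (b) follows. ∎

Let $\Phi(y)$ be the barycenter of $\Phi_z(y)$, where $z$ has law $\mu_y$. Its *displacement* $\sup_y d(y,\Phi y)$ is at most $3a_1$. For $y\in B_S(x)$, replace $\mu_y$ by $\mu_x$ one factor at a time. By Lemma 2.2(b) the barycenter moves by at most $\eta d(x,y)$. Thus for $y,y'\in B_S(x)$,
$$d(\Phi y,\Phi y')\le\mathbf E_{z\sim\mu_x}|f^zy-f^zy'|+\eta\big(d(x,y)+d(x,y')\big).\tag3$$
Taking $y=x$ and using that $X$ is geodesic, we see that $\Phi$ is $(1+\eta)$-Lipschitz.

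**Proposition 2.1.** *Let $0<\theta\le1/2$, and let $\Theta:X\to X$ be $(1+\theta^2)$-Lipschitz with displacement $\le T$. Then there is a $(1+2\theta)$-Lipschitz map $\Theta':X\to X$ with displacement $\le T/\theta$ such that*
$$d(\Theta'x,\Theta'y)\le d(\Theta\Theta'x,\Theta\Theta'y)+\theta\,d(x,y).$$

*Proof.* The map sending $p$ to the point at fraction $\theta$ of the way from $\Theta p$ to $x$ is a strict contraction. Let $\Theta'x$ be its fixed point. Then $\theta\, d(x,\Theta'x)\le d(\Theta'x,\Theta\Theta'x)\le T$. Convexity of the metric gives
$$d(\Theta'x,\Theta'y)\le(1-\theta)d(\Theta\Theta'x,\Theta\Theta'y)+\theta\,d(x,y),$$
which implies the other two assertions. ∎

Call a subset of $X$ *thin* if, for all $t\ge\rho\ge\lambda$, each of its subsets with pairwise distances in $[\rho,t]$ has at most $(5t/\rho)^k$ points.

**Lemma 2.3.** *There is $p$ such that for every $s\ge2$ there is a $(1+1/s)$-Lipschitz map $\Psi:X\to X$ with displacement $\le s^p$ for which all the sets $\Psi(B_s(x))$ are thin.*

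*Proof.* Put $M=(20s/\lambda)^k+1$ and $\theta=\lambda/(8sM^2)$. Construct $\Phi$ with $S=2s$ and $\eta=\theta^2$, using the kernels of Lemma 2.1. Then $a_1$ can be taken polynomial in $s$. Let $\Psi=\Phi'$ be given by Proposition 2.1.

If $\Psi(B_s(x))$ is not thin, this is witnessed by numbers $\rho\le t\le4s$ and a set $Z$ of at most $M$ points. By Proposition 2.1 and (3), for $y,y'\in Z$ we have
$$\mathbf E_{z\sim\mu_{\Psi x}}\big(d(y,y')-|f^zy-f^zy'|\big)\le4\theta s.$$
The integrands are nonnegative, so for some $z$ all of them are at most $\lambda/2$. Then $f^z$ embeds $Z$ in $\mathbf R^k$ with pairwise distances in $[\rho/2,t]$. Comparing volumes gives $|Z|\le(1+4t/\rho)^k$, a contradiction. ∎

Since $X$ need not be locally finite, the existence of a finite coloring at a large scale requires proof.

**Lemma 2.4.** *There are $A,r_0\ge2$ such that for every $r\ge r_0$ the space $X$ has an $(r,Ar)$-coloring with finitely many colors.*

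*Proof.* We first find $A$ such that, for $r,D\ge2$, every $(r,D)$-coloring of a subset of $X$ refines to an $(r,Ar)$-coloring with at most $D^{Ar}$ times as many colors. Let a tile lie in $B_R(o)$. Let $h$ be the geodesic contraction towards $o$ with ratio $\alpha=\lambda/r$, and subdivide the tile by the basic color of $h(y)$. A new tile is mapped by $h$ into a basic tile. So it lies in a ball of radius $(1-\alpha)R+1$, which is at most $(1-\alpha/2)R$ if $R\ge2/\alpha$. After at most $1+2\alpha^{-1}\ln D$ repetitions all tiles have diameter $\le4r/\lambda$. Each repetition multiplies the number of colors by $k$. This gives $A$.

Next apply Lemma 2.3 with $s=r$, and take the preimages of the basic tiles under $\Psi$. For some $q\ge2$ independent of $r$, they partition $X$ into parts of diameter $\le r^q$, and every $r$-ball meets at most $r^q$ parts.

Fix a bounded set $Z$. Let $\mathcal S(r)$ be the statement that $Z$ has an $(r,Ar)$-coloring with at most $2^{r^{q+1}}$ colors. Put $R=3r^q$. We show that $\mathcal S(R)$ implies $\mathcal S(r)$ for $r\ge r_0$, with $r_0$ independent of $Z$.

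Restrict the partition to $Z$, and give each part the color which one of its points has by $\mathcal S(R)$. This is an $(r,(A+1)R)$-coloring $c$ in which every $r$-ball sees at most $r^q$ colors. Write the colors as binary words of length $b=\lceil R^{q+1}\rceil$. For each color $c'\ne c(x)$ seen in $B_r(x)$, record a position where $c'$ differs from $c(x)$, together with the digit of $c(x)$ there. The set of these records is the new color of $x$.

If $d(x,y)\le r$ and $c(x)\ne c(y)$, then $x$ has a record which $y$ cannot have. So we again have an $(r,(A+1)R)$-coloring. Refining it, we get an $(r,Ar)$-coloring with at most
$$(2b+1)^{r^q}\big((A+1)R\big)^{Ar}=2^{O(r^q\log r)}$$
colors. This proves the implication.

The statement $\mathcal S(r)$ is trivial for $r\ge\operatorname{diam}Z$, so it holds for all $r\ge r_0$. Being an $(r,Ar)$-coloring is a condition on finite chains. Hence Tychonoff's theorem gives such a coloring of $X$. ∎

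Fix $\rho\ge r_0$ and a $(\rho,A\rho)$-coloring with colors $1,\dots,M$. We denote its tiles by $T$. Put $\ell=(M+3)(A+1)\rho$. Fix also a $(3\ell,3A\ell)$-coloring with colors $1,\dots,M'$, whose tiles we call *windows*. For a window $W$ let $\mathcal T(W)=\{T\mid d(T,W)\le\ell\}$. These families are disjoint for distinct windows of the same color.

**Lemma 2.5.** *For each $i=0,\dots,M'$ there is $\kappa_i>0$ with the following property. For every $\epsilon>0$ there are a $(1+\epsilon)$-Lipschitz map $\Theta:X\to X$ of finite displacement and $\epsilon$-Lipschitz functions $p_T:X\to\mathbf R$ such that for every $x$:*

(a) *$p_T(x)\ge1-i/(4M')$ if $\Theta x\in T$;*

(b) *some thin set meets all tiles $T$ with $p_T(x)>-1+i/(4M')$;*

(c) *if $\Theta x$ lies in a window $W$ of color $\le i$, then fewer than $k$ tiles $T\in\mathcal T(W)$ satisfy $|p_T(x)|\le\kappa_i$.*

*Proof.* For $i=0$ take $\kappa_0=1$ and $\Theta=\Psi$ from Lemma 2.3 with $s$ large. Put $p_T(x)=\max\{-1,1-2d(x,\Psi^{-1}T)/s\}$.

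Assume the statement for $i$, and put $\kappa=\min\{\kappa_i/4,1/(8M')\}$. A thin set meets at most $N_0$ tiles of any $\mathcal T(W)$, where $N_0$ depends only on $k,A,M$. Choose disjoint finite sets $E_1,\dots,E_k\subset\mathbf R$ with algebraically independent union. We require each of them to have at least $N_0$ points within $\kappa/2$ of every point of $[-\frac12,\frac12]$. Every square matrix with distinct entries from $\bigcup E_j$ is invertible. So there is $\kappa'\in(0,\frac14)$ such that every such matrix sends every probability vector to a vector of sup-norm $>\kappa'$.

Let $D$ be large and $\theta=1/(5D)$. Take $\Theta,p_T$ from the induction hypothesis with $\theta^2$ in place of $\epsilon$. Take $\Theta'$ from Proposition 2.1. Let $W$ be a window of color $i+1$.

For an atom $v$ of $\phi$ of color $j$, and for $T\in\mathcal T(W)$, choose a number $q_{v,T}$ as follows. If $|p_T(v)|>\frac12$, it is $p_T(v)$. Otherwise it is a point of $E_j$ within $\kappa/2$ of $p_T(v)$, with distinct points for distinct $T$. This is possible by (b). The functions
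$$\tilde p_T(x)=\sum_v\phi_x(v)q_{v,T}$$
are $C$-Lipschitz and within $\kappa$ of $p_T$. If $|\tilde p_T(x)|\le\kappa'$, then $|p_T(v)|\le\frac12$ for all atoms $v$ of $\phi_x$. These atoms have distinct colors. So by the choice of $\kappa'$, at each $x$ this happens for fewer than $k$ tiles $T$.

The functions $\tilde p_T$ vary too fast, so we evaluate them at a slowly varying point. Let $Y=(\Theta\Theta')^{-1}W$ and $b=3A\ell+1$. Points of $Y$ at distance $\le5D$ have $\Theta'$-images at distance $\le b$. For every $v$ with $B_D(v)\cap Y\ne\emptyset$, choose a point $\bar v$ in this intersection. For $x\in Y$ let $c(x)$ be the barycenter of $\Theta'\bar v$, where $v$ is drawn from the kernel of Lemma 2.1 at $x$. Then
$$d(c(x),\Theta'x)\le b,\qquad d(c(x),c(y))\le Cb\,d(x,y)/\sqrt D\quad\text{if }d(x,y)\le D.$$

On $Y$ put $e_T=\tilde p_T\circ c-p_T\circ\Theta'$. For large $D$ we have $|e_T|\le2\kappa$. Treating the distances $\le D$ and $>D$ separately, we see that $\operatorname{Lip}e_T\to0$ as $D\to\infty$, uniformly in $T$ and $W$. Extend $e_T$ to $X$ with the same bound and Lipschitz constant. Do this for all windows of color $i+1$, and put $e_T=0$ for the remaining tiles.

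For large $D$, the map $\Theta\Theta'$ and the functions $p_T\circ\Theta'+e_T$ satisfy the statement with $\kappa_{i+1}=\min\{\kappa_i/2,\kappa'\}$. Indeed, the old conditions pass from $\Theta'x$ to $x$ because $|e_T|\le2\kappa$. The new case of (c) holds because on $Y$ the new functions equal $\tilde p_T\circ c$. ∎

**Theorem 2.1.** *Every CAT(0) complex has finite asymptotic dimension.*

*Proof.* Apply Lemma 2.5 with $i=M'$ and $\epsilon=\min\{1,\kappa_{M'}/\rho\}$. Call two distinct tiles *adjacent* if their distance is $<\rho$. Adjacent tiles have different colors.

For $y\in X$, go through the tiles with $p_T(y)>0$ in the order of their colors. Select each one which is not adjacent to a tile already selected. By (a), some selected tile $J(y)$ is equal or adjacent to the tile containing $\Theta y$. Thus $d(J(y),\Theta y)\le(A+1)\rho$, and the fibers of $J$ form a uniformly bounded cover.

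Let $y$ range over $B_\rho(x)$. Then $J(y)$ is within $(A+3)\rho$ of $\Theta x$. The set $I(y)$ of selected tiles within this distance of $\Theta x$ depends only on the signs of $p_T(y)$ for $d(T,\Theta x)\le\ell$. By (c), fewer than $k$ of these signs vary, so $I(y)$ takes at most $2^k$ values. By (b), $|I(y)|\le(5(4A+6))^k$. Hence $B_\rho(x)$ meets at most $(10(4A+6))^k$ fibers. This bound does not depend on $\rho$. ∎

**Lemma 2.6.** *For all $\rho,\beta>0$ there are a bounded 1-Lipschitz function $u:X\to\mathbf R$ and a number $\Lambda_0$ such that, for every unit speed geodesic $\gamma:[0,\Lambda]\to X$ and every $a\in\mathbf R$, the set*
$$\{t\mid |u(\gamma(t))-a|\le\rho\}$$
*has measure at most $\beta\Lambda+\Lambda_0$.*

*Proof.* Put $N=(\operatorname{asdim}X+1)^k$ and $M=kN$. Choose an integer $b\ge4$ with $8kN(\rho+6)/b\le\beta/2$. Let $S=b^{2M}$ and $\eta=\min\{1,\beta/2\}/(NS^2)$. Construct $\Phi$ from kernels with $\operatorname{asdim}X+1$ colors. Then the tuples $z$ have $N$ colors, each $\mu_x$ has at most one atom of each color, and $\|\mu_x-\mu_y\|\le\eta d(x,y)$.

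Number the pairs (color $\alpha$, index $j\le k$) by $l=1,\dots,M$. Define
$$h_l(x)=\sum_{z\text{ of color }\alpha}\mu_x(z)\operatorname{dist}\big(b^{-2l}f_j^z(x),\mathbf Z\big),\qquad u=\sum_lb^lh_l.$$
Each $h_l$ takes values in $[0,\frac12]$ and is $2b^{-2l}$-Lipschitz. So $u$ is bounded and 1-Lipschitz.

Cut $\gamma$ into segments $[x_i,x_{i+1}]$ of length $S$ and a shorter remainder. Put
$$\delta_i=S-\mathbf E_{z\sim\mu_{x_i}}|f^zx_i-f^zx_{i+1}|\ge0.$$
The map $\Phi$ moves the first and last $x_i$ by at most $3a_1$. So summing (3) gives $\sum\delta_i\le\eta\Lambda+6a_1$. Therefore the segments with $\delta_i>1/(NS)$, together with the remainder, have total length at most $\beta\Lambda/2+\Lambda_0$, where $\Lambda_0=6a_1NS^2+S$.

Consider any other segment, and take $z$ of weight $\omega=\mu_{x_i}(z)\ge1/N$. The curve $f^z\circ\gamma$ in $\mathbf R^k$ is 1-Lipschitz on this segment, and its chord has length $c\ge S-1/S$. By Stewart's identity it differs from the linear parametrization of the chord by at most $\frac12\sqrt{S^2-c^2}\le1$. Some coordinate $j$ of that parametrization has slope $s$ with $1/(2k)\le|s|\le1$. Let $l$ correspond to $j$ and the color of $z$. The weight of $z$ varies by at most $1/S$ along the segment.

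Cut the segment into intervals of length $b^{2l}$. On each of them, the terms of $u$ with index $<l$ vary in total by at most $b^{l-1}$. Those with index $>l$ vary by at most $4b^{l-1}$. So, up to an error of $6b^{l-1}$, the function $u(\gamma(t))$ equals
$$c_0+\omega b^l\operatorname{dist}(sb^{-2l}t+c_1,\mathbf Z)$$
for some constants $c_0,c_1$. The condition $|u-a|\le\rho$ confines the last factor to an interval of length $2N(\rho+6)/b$. This holds for a fraction at most $8kN(\rho+6)/b\le\beta/2$ of the times. ∎

## §3 Asymptotic dimension of groups acting on CAT(0) complexes

Let a countable group $G$, with a proper left-invariant metric, act on $X$. We assume that
$$n=\sup_\sigma(\operatorname{asdim}G_\sigma+\dim\sigma)<\infty.$$
Barycentric subdivision does not increase $n$, since the stabilizer of a new simplex preserves the old cell carrying it. So we keep the conventions of §2. Put $N=\operatorname{asdim}X$. Fix $x_0\in X$, and let $\pi(g)=gx_0$. For a finite subcomplex $L$ and a simplex $\sigma$ put $Y_\sigma(L)=\{g\in G\mid\sigma\subset gL\}$.

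**Assertion 3.1.** *For all $L$ and $r$ there is $D$ such that every $Y_\sigma(L)$ has an $(r,D)$-coloring with $n-\dim\sigma+1$ colors.*

*Proof.* After a left translation, a nonempty $Y_\sigma(L)$ is one of the finitely many such sets with $\sigma\subset L$. Each of these is a finite union of cosets $G_\sigma h$. So it lies in a bounded neighborhood of $G_\sigma$. ∎

**Proposition 3.1.** *Given $D,r,\delta>0$, there is a compact set $K\subset X$ with the following property. For every $o\in X$ there is a map $c_o:\pi^{-1}(B_D(o))\to X$ with $c_o(g)\in gK$, such that $d(c_o(g),c_o(g'))\le\delta$ whenever $d(g,g')\le r$.*

*Proof.* Let $K_0=\{x_0\}$, and let $K_{j+1}$ be the union of all geodesics with endpoints in $B_r(1)K_j$. These sets are compact and increasing. Let $p_j(g)$ be a point of $gK_j$ nearest to $o$, and put $v_j(g)=d(o,p_j(g))^2\le D^2$.

Suppose that $d(g,g')\le r$. Then $v_j(g)$ and $v_j(g')$ are at most $v_{j-1}(g)$. The midpoint of $p_j(g)$ and $p_j(g')$ lies in $gK_{j+1}$. So the CAT(0) inequality gives
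$$d(p_j(g),p_j(g'))^2\le4\big(v_{j-1}(g)-v_{j+1}(g)\big).$$
The sum over $j\ge1$ is at most $8D^2$. Take $J\ge8D^2/\delta^2$, and let $c_o(g)$ be the barycenter of $p_1(g),\dots,p_J(g)$. The Cauchy–Schwarz inequality gives the estimate. For $K$ take the set of barycenters of $J$-tuples in $K_J$. ∎

**Proposition 3.2.** $\operatorname{asdim}G<\infty$.

*Proof.* Let $r$ be given. Pulling back a coloring of $X$ by $\pi$, we color $G$ with $N+1$ colors so that every monochromatic $r$-component lies in a set $\pi^{-1}(B_D(o))$, with $D$ fixed. Apply Proposition 3.1 with $\delta=\lambda$. Subdivide each component by the basic color of $c_o(g)$.

On a new component, $\xi_v(c_o(g))\ge1/k^2$ for a single vertex $v$. Only finitely many coordinates reach $1/k^2$ on the compact set $K$. Let $L$ be the set of the corresponding vertices. Then the component lies in $Y_v(L)$. By Assertion 3.1 we obtain an $(r,D')$-coloring of $G$ with $(N+1)k(n+1)$ colors. ∎

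The following lemma uses the individual bounds on the stabilizers. It is essential that its constant does not depend on $K$.

**Lemma 3.1.** *For $m>n$ there is $C\ge1$ with the following property. For every compact $K\subset X$ and every $\delta>0$ there is $\epsilon>0$ such that, if $F^0:G\times X\to\mathbf R^m$ is $\epsilon$-Lipschitz in $g$ and 1-Lipschitz in $x$, then there is a map*
$$F:\{(g,x)\mid x\in gK\}\to\mathbf R^m$$
*which is $\delta$-Lipschitz in $g$, is $C$-Lipschitz in $x$, and satisfies $|F-F^0|\le C$ and $|F|\ge1/C$.*

*Proof.* Let $q(x)$ be the point whose barycentric coordinates are proportional to $(\xi_v(x)-1/(2k))_+$. The map $q$ is equivariant and Lipschitz into the $\ell^1$-metric. The set $q(K)$ lies in a finite subcomplex $L$. Write $Y_\sigma=Y_\sigma(L)$ and $\bar F(g,\xi)=\sum_v\xi_vF^0(g,v)$.

Consider the biaffine maps $\Delta^a\times\Delta^b\to\mathbf R^m$ with $a+b\le n$ and rational values at the vertices. Their images form a countable family of null sets. So we can fix $w\in\mathbf R^m$ such that every such map with vertex values in $w+\mathbf Q^m$ misses $0$.

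We prove the following by induction on $d$, starting with the empty case $d=-1$ and $C_{-1}=1$.

*There is $C_d\ge1$, independent of $L$, such that for every $\delta>0$ and all sufficiently small $\epsilon$ there is a map $F_d$ on $\bigcup_{\dim\sigma\le d}Y_\sigma\times\sigma$ which is $\delta$-Lipschitz in $g$, is $C_d$-Lipschitz on each $\{g\}\times\sigma$, and satisfies $|F_d-\bar F|\le C_d$ and $|F_d|\ge1/C_d$.*

Put $c=1/(8C_{d-1})$. By Assertion 3.1 and Proposition 1.1, there is $D$ such that for every $d$-simplex $\sigma$ the set $Y_\sigma$ has a $(\delta/2,D)$-kernel $\nu$ with $n-d+1$ colors. Take $F_{d-1}$ for $\delta'=\min\{\delta/2,c/D\}$, with $\epsilon\le\delta'$.

Extend $F_{d-1}$ from $Y_\sigma\times\partial\sigma$ to $Y_\sigma\times\sigma$ by coning, with the value of $\bar F$ at the barycenter. The extension $H$ is within $C_{d-1}$ of $\bar F$. It is $\delta'$-Lipschitz in $g$ and $C'$-Lipschitz in $\xi$, where $C'$ depends only on $C_{d-1}$ and $d$.

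Fix a subdivision of the $d$-simplex of mesh $\le c/C'$, with barycentric coordinates $\psi_a$. Fix a translated lattice in $w+\mathbf Q^m$ and a rounding $[\,\cdot\,]$ to it with error $\le c$. Put
$$H'(g,\xi)=\sum_{h,a}\nu_g(h)\psi_a(\xi)\,[H(h,a)].$$
Every value which occurs here with nonzero weight is within $3c$ of $H(g,\xi)$. Thus $|H'-H|\le3c$, the map $H'$ is $\delta$-Lipschitz in $g$, and its Lipschitz constant in $\xi$ is bounded independently of $L$ and $\delta$.

Each value of $H'$ lies in a biaffine image as above, with lattice vertices and diameter $\le1$. Only finitely many of these images meet the unit ball. Hence $|H'|$ has a positive lower bound independent of $L$ and $\delta$.

Within distance $4c/C'$ of $\partial\sigma$ we have $|H|\ge4c$. Put $\chi(\xi)=\min\{1,C'd(\xi,\partial\sigma)/(4c)\}$, with $\chi=1$ for $d=0$. Then $F_d=(1-\chi)H+\chi H'$ has norm at least $c$ wherever $\chi<1$, and it agrees with $F_{d-1}$ over $\partial\sigma$. This completes the induction.

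Finally put $F(g,x)=F_{\dim X}(g,q(x))$. Note that $|\bar F(g,q(x))-F^0(g,x)|\le1$. The Lipschitz bound in $x$ follows from Proposition 1.2 for nearby points, and from the bound on $|F-F^0|$ for the others. ∎

**Theorem 3.1.** *For every countable group $G$ acting on a CAT(0) complex $X$,*
$$\operatorname{asdim}G\le\sup_\sigma\,(\operatorname{asdim}G_\sigma+\dim\sigma).$$

*Proof.* We may assume that $X$ is not a point and that the right-hand side $n$ is finite. By Proposition 3.2 it suffices to show that, for $m>n$, the inequality $\operatorname{asdim}G\le m$ implies $\operatorname{asdim}G\le m-1$. Note that $m\ge2$. Let $C$ be the constant of Lemma 3.1.

Let $\epsilon>0$. Take a kernel on $G$ with $m+1$ colors and Lipschitz constant $\epsilon$. We regard it as an $\epsilon$-Lipschitz map $\nu:G\to P$, where the simplices of $P$ are the subsets of the supports. Thus $\dim P\le m$, and the vertices of $P$ are elements of $G$. Choose $r\ge\max\{1,1/\epsilon\}$ which bounds the diameters of the sets $\{g\}\cup\operatorname{supp}\nu_g$. Choose $r_1\ge1$ such that $d(g,g')\le r$ implies $d(\pi g,\pi g')\le r_1$. Put
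$$r_2=r_1+5(N+1),\qquad\rho=(C+1)(r_2+2),\qquad\beta=\big(2C(1+Cr_2)\big)^{1-m}.$$
Take $u$ and $\Lambda_0$ from Lemma 2.6, and let $\Lambda=(N+1)(\Lambda_0+r_2+3)/\beta$.

*Paths in $X$.* Take a $(1/(\Lambda r_1),D)$-kernel $\chi$ on $X$ with colors $0,\dots,N$. Take the maps $c_o$ of Proposition 3.1 for $D$, $r$ and $\delta=1$. For $g\in G$ define a path $\gamma_g:[0,\Lambda]\to X$ starting at $\pi g$. Go through the atoms $o$ of $\chi_{\pi g}$ in the order of their colors. For a time $\Lambda\chi_{\pi g}(o)$, move towards $c_o(g)$ at unit speed, and wait there upon arrival.

Let $\tau$ be a simplex of $P$ with a chosen vertex $g$. Let $d_t$ be the diameter of the set of points $\gamma_h(t)$, where $h$ runs over the vertices of $\tau$. Shorten each of the time intervals of $\gamma_g$ by 1 at both ends, obtaining possibly empty intervals $J_0,\dots,J_N$. We have $\Lambda\|\chi_{\pi g}-\chi_{\pi h}\|\le1$. So during $J_i$ all the paths $\gamma_h$ use the same atom $o$, and their targets are within 1 of each other.

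By (1), motion towards a common target does not increase distances. Moving the target by at most 1 changes the position by at most 1, since the position after time $t$ is the projection of the target onto the $t$-ball about the starting point. Outside the $J_i$, distances grow at rate at most 2. Therefore $d_t\le r_2$ for all $t$. Moreover, once $\gamma_g$ has waited for a time $r_2+1$ within $J_i$, all the paths have arrived. Then $d_t\le1$ for the rest of $J_i$.

Apply Lemma 2.6 to the moving parts of $\gamma_g$. For every $a\in\mathbf R$ we obtain
$$d_t\le1\quad\text{or}\quad|u(\gamma_g(t))-a|>\rho\tag4$$
outside a set of times of measure at most $\beta\Lambda+(N+1)(\Lambda_0+r_2+3)=2\beta\Lambda$.

For $p=(p_h)\in P$, let $\varphi_t(p)$ be the barycenter of the points $\gamma_h(t)$ with weights $p_h$. It is 1-Lipschitz in $t$ and $d_t$-Lipschitz on $\tau$. It is built from the points $\pi h$ and $c_o(h)$ by a bounded number of geodesics and one barycenter of at most $m+1$ points. Since $B_r(1)$ is finite, there is a compact $K\subset X$ such that $\varphi_t(\tau)\subset hK$ for all $t$, all $\tau$, and all vertices $h$ of $\tau$.

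*Maps to the sphere.* Put $H=2(C+1+\sup|u|)+Cr_2$. Take an $(R,D')$-coloring of $G$ with colors $0,\dots,m$. Let $f_i(g)$ be the weight of the color $i$ in its kernel, and let $f=\sum f_ie_i:G\to\Delta$. Fix a unit vector $e\in\mathbf R^m$, and put
$$F^0(g,x)=Hf(g)+u(x)e.$$
We take $R>9r$ so large that two conditions hold. First, each $f_i$ varies by less than $1/(m+1)$ on sets of diameter $\le r$. Second, Lemma 3.1 applies to $F^0$ with this $K$ and $\delta=1/(2Cr)$. Let $F$ be the resulting map, and put
$$V_t(p)=\sum_hp_hF(h,\varphi_t(p)).$$
On a simplex $\tau$ with vertex $g$, this is within $1/(2C)$ of $F(g,\varphi_t(p))$. Hence on $\tau$,
$$|V_t|\ge\frac1{2C},\qquad\operatorname{Lip}V_t\le1+Cd_t,\qquad|V_t|\ge|Hf(g)+u(\gamma_g(t))e|-r_2-C-1.$$

So the Lipschitz constant of $V_t/|V_t|$ on $\tau$ is always at most $2C(1+Cr_2)$. Apply (4) with $a=-H\langle f(g),e\rangle$. In the first case of (4) the constant is at most $2C(1+C)$. In the second case $|V_t|\ge1+Cr_2$, and the constant is at most 1. By the choice of $\beta$,
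$$\frac1\Lambda\int_0^\Lambda\operatorname{Lip}\big((V_t/|V_t|)|_\tau\big)^{m-1}dt\le2+\big(2C(1+C)\big)^{m-1}.\tag5$$

Let $\psi:P\to\Delta$ be the simplicial map sending a vertex $g$ to some $e_i$ with $f_i(g)$ maximal. Let $P_0$ be the full subcomplex on the vertices with $f(g)\in\partial\Delta$. Let $\omega$ be the simplexwise affine function which is 0 at these vertices and 1 at the others. Define $F_t$ as the radial projection of
$$(1-\omega)H\psi+\omega V_t.$$

On a simplex disjoint from $P_0$ this is $V_t/|V_t|$. Suppose that $\tau$ has a vertex $g$ with $f_i(g)=0$. Then $f_i<1/(m+1)$ at all its vertices, so $\psi(\tau)$ lies in the face $\Delta_i$ opposite to $e_i$. Also $V_t(\tau)$ is within $H/2$ of $Hf(g)\in H\Delta_i$. So on $\tau$ the displayed map has norm at least $H/2$ and Lipschitz constant at most $(3m+2)H$. Therefore $\operatorname{Lip}(F_t|_\tau)\le6m+4$.

We have shown that $\psi(P_0)\subset\partial\Delta$, and $F_t=\psi$ on $P_0$. In view of (5), the Averaging Theorem gives a $C_1$-Lipschitz map $\Psi:P\to\partial\Delta$ equal to $\psi$ on $P_0$. Here $C_1\ge1$ depends only on $C$ and $m$. In particular it does not depend on $\epsilon$.

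*The cover.* Let $U_i\subset G$ be the set where the $i$-th barycentric coordinate of $\Psi\nu$ is positive. No point lies in all $m+1$ of these sets.

If $g\in U_i$, then the carrier of $\nu_g$ has a vertex $h$ with $f_i(h)>0$. Indeed, if the carrier lies in $P_0$, then $\psi(h)=e_i$ for one of its vertices. Otherwise it has a vertex at which all coordinates of $f$ are positive. So $U_i$ lies in the $r$-neighborhood of $\{f_i>0\}$. The $3r$-components of the latter set are uniformly bounded, since $R>9r$.

Thus the $r$-components of the sets $U_i$ form a uniformly bounded cover of $G$ of order $\le m$. At each point some coordinate of $\Psi\nu$ is at least $1/m$. Hence every ball of radius $1/(2mC_1\epsilon)$ lies in a member of this cover. Since $\epsilon$ is arbitrary, $\operatorname{asdim}G\le m-1$. ∎

## §4 Asymptotic dimension of complexes of groups and Artin groups

Consider a nonpositively curved complex of groups over a finite connected piecewise Euclidean or piecewise hyperbolic complex. It is developable, and its universal development is a CAT(0) complex [BH, III.C.4.17].

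**Corollary 4.1.** *Let $G$ be the fundamental group of such a complex of countable groups $G_\sigma$. Then*
$$\max_\sigma\operatorname{asdim}G_\sigma\le\operatorname{asdim}G\le\max_\sigma(\operatorname{asdim}G_\sigma+\dim\sigma).$$
*Both inequalities are equalities if the maximum on the right is attained at a vertex.*

*Proof.* The local groups embed in $G$, and their conjugates are the cell stabilizers in the development. Apply Theorem 3.1. ∎

Let $A$ be an Artin group with a finite standard generating set. A set $T$ of generators is *spherical* if the corresponding Coxeter group is finite. The group $A$ is *two-dimensional* if the largest spherical sets have two elements. Special cases of the next statement were proved in [Ts2].

**Corollary 4.2.** *Every two-dimensional Artin group has asymptotic dimension 2.*

*Proof.* The Deligne complex of $A$ with the Moussong metric is a CAT(0) complex [CD]. A $d$-simplex corresponds to a chain $T_0\subsetneq\dots\subsetneq T_d$ of spherical sets. Its stabilizer is conjugate to $A_{T_0}$, and $d\le2-|T_0|$. For $|T_0|=0,1,2$, the group $A_{T_0}$ is respectively trivial, infinite cyclic, or virtually the product of $\mathbf Z$ and a nontrivial free group. Thus $\operatorname{asdim}A_{T_0}=|T_0|$. Theorem 3.1 gives the upper bound, and a subgroup $A_T$ with $T$ spherical and $|T|=2$ gives the lower bound. ∎

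REMARK. A complex with a cocompact action automatically has finitely many shapes of cells. Without this condition Theorem 2.1 fails already in dimension 2 (see the examples cited in [BCGO, §1]). Our argument does not decide whether $(*)$ holds for actions on such complexes.
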